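\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\tr}{\mathsf t}
\newcommand{\rot}{\mathsf r}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Commensurability of Gapped Ground States]{Commensurability of Gapped Ground States\\ of Two-Dimensional Quantum Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is a standard principle of many-body physics that a periodic system at irrational filling cannot be gapped. We prove it in the infinite plane for quantum spin systems with a conserved charge: a translation invariant gapped ground state that obeys the entanglement area law has a rational charge density $\nu$. Topological order is allowed, and nothing is assumed about the anyon content or the degeneracy on a torus. More generally, if the state is invariant under magnetic translations with an arbitrary real flux $\phi$ per plaquette and has Hall conductance $\sigma$, then $\nu-\sigma\phi$ is rational. By the recent two-dimensional area law, the entropy hypothesis is automatic for thermodynamic limits of unique gapped ground states on squares or spheres. The proof inserts flux quanta with the spectral flow, shows that some number of them is invisible on a surrounding ring, and then translates the inside of the ring relative to the outside.
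\end{abstract}

\maketitle

\section{Introduction}

Mott insulators, magnetization plateaus and quantum Hall liquids are observed at special values of the density. The accepted explanation is a commensurability principle that goes back to Lieb, Schultz and Mattis \cite{LSM} and was formulated in all dimensions by Oshikawa \cite{Osh}. A featureless gapped ground state carries an integer charge per unit cell. A fractional charge is possible if the state enlarges the unit cell or has topological order. An irrational charge should not be possible at all. In this paper we prove the last assertion for the infinite square lattice, for states that obey the area law.

In one dimension a translation invariant gapped ground state has integer filling \cite{YOA,Tas}. In higher dimensions, the rigorous results originate with Hastings \cite{Has} and Nachtergaele and Sims \cite{NS07}, and they concern finite systems that are periodic in at least one direction. The closest to ours is due to Bachmann, Bols, De Roeck and Fraas \cite{BBDF}. They assume a fixed number $p$ of locally indistinguishable ground states below a gap on large tori, and obtain fractional constraints with denominator $p$ on the filling. They also obtain an interacting version of the relation of Dana, Avron and Zak \cite{DAZ} between density, flux and Hall conductance; see also \cite{LRO}. In these arguments the denominator comes from the assumed degeneracy.

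A gapped state of the plane does not come with such a number. For the Hall conductance, invertibility of the state \cite{KS} or finiteness of its anyon theory \cite{BCFO} has been assumed instead. Weakly interacting Hofstadter models are treated in \cite{MMMTW}. We know of no earlier argument that excludes an irrational density in the plane without a hypothesis of this kind.

Our main result is Theorem~\ref{thm:main}. Consider a finite-range, charge conserving spin system on $\Z^2$ and a gapped ground state that obeys the area law on rectangles. Suppose both are invariant under magnetic translations with flux $\phi$. Then the density $\nu$ and the Hall conductance $\sigma$ satisfy
\[
\nu-\sigma\phi\in\mathbb Q .
\]
For ordinary translations, $\phi=0$ and the density is rational. For an arbitrary infinite-volume state the area law is an assumption, and we do not remove it. For limits of unique gapped ground states on squares or spheres it follows from the theorem of \cite{OAI}, so that in this case the gap suffices (Corollary~\ref{cor:finite}). We do not treat fermions, and we obtain no explicit bound on the denominator.

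The main tool is the spectral flow of Bachmann, Michalakis, Nachtergaele and Sims \cite{BMNS}, which is based on the quasi-adiabatic continuation of Hastings and Wen \cite{Has,HW}. Its generator is a sum of almost local terms. It can therefore be restricted to a segment, and applied to a gauge rotation it then creates a pair of flux quanta \cite{BBDF,KS}. In the physical picture of \cite{PV,CZBVB}, a bundle of $j$ flux quanta acquires the phase $e^{2\pi ij\nu}$ when it circles a unit cell. Hence $j\nu$ should be an integer if that bundle is a trivial excitation. The difficulty is to show that such a $j$ exists.

We do this by counting. At length scale $L$ we create about $L^{1/4}$ different flux states. The area law and the gap imply that a ring around the flux holds only $o(\log L)$ bits of information about which state was created. Two of the states must then overlap on the ring, and the gap forces them to agree there.

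Several ideas used along the way have precedents. The checkerboard argument that bounds the information is modelled on Bravyi, Poulin and Terhal \cite{BPT} and its entropic form in \cite{FHKK}. Mixtures of anyon states are used in entropy inequalities in \cite{SKK,Lev}, and Lemma~\ref{lem:cell} contains leading-order versions of the axioms of \cite{SKK}. A small mutual information across a collar is amplified by means of the gap in \cite{OAI}; our Lemma~\ref{lem:dich} serves the same purpose with a different proof.

Section~\ref{sec:setup} contains the assumptions and this amplification lemma. The entropy estimate is proved in Section~\ref{sec:collar}, where the charge plays no role. In Section~\ref{sec:flux} we construct the flux states and find an invisible one. In Section~\ref{sec:main} we prove the main theorem and apply it to thermodynamic limits.

\section{Gapped ground states and a dichotomy for correlations}\label{sec:setup}

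We use the sup norm on $\Z^2$ and write $X^{+\ell}$ for the set of sites within distance $\ell$ of $X$. Each site carries the matrix algebra $M_d$. The quasi-local algebra is $\cA$, and $\cA_X$ is the subalgebra of observables supported in $X$.

\begin{assumption}\label{ass:model}
There are self-adjoint charges $q_x\in\cA_{\{x\}}$ with integer spectrum. We put $Q_X=\sum_{x\in X}q_x$. There are self-adjoint interaction terms $h_z\in\cA_{\{z\}^{+R}}$ that commute with $Q_{\{z\}^{+R}}$. Let $\rot_s$ be the automorphism given by conjugation with $e^{isq_x}$ at every site. There are automorphisms $\tr_1,\tr_2$ and a number $\phi\in\mathbb R$ such that
\[
\tr_i(\cA_{\{x\}})=\cA_{\{x+e_i\}},\qquad \tr_i(q_x)=q_{x+e_i},\qquad \tr_i(h_z)=h_{z+e_i},\qquad
\tr_2\tr_1=\rot_{2\pi\phi}\,\tr_1\tr_2 .
\]
\end{assumption}

Let $\delta(A)=i\sum_z[h_z,A]$, and let $\tau_t$ be the dynamics generated by $\delta$.

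\begin{assumption}\label{ass:gap}
The state $\omega$ is invariant under $\tr_1$ and $\tr_2$. For some $\gamma>0$ and all local $A$,
\[
-i\,\omega(A^*\delta(A))\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).
\]
\end{assumption}

We work in the GNS representation $(\cH,\Omega)$ of $\omega$. Its Hamiltonian satisfies $H\Omega=0$ and $H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$, and the representation is irreducible. The unitary that implements $\tr_2$ and fixes $\Omega$ is denoted by $T$. The density is $\nu=\omega(q_0)$. We write $\omega_X$ for the marginal on $X$ and $S(X)$ for its von Neumann entropy, which is invariant under translations of $X$.

\begin{assumption}\label{ass:area}
There is $\alpha>0$ such that $S(X)\le\alpha(a+b)$ for every $a\times b$ rectangle $X$.
\end{assumption}

These three assumptions are in force until Section~\ref{sec:limit}. Constants $C,c>0$ may depend on the model and on $\omega$, and may change from line to line.

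We use the Lieb--Robinson bound \cite{LR,NSY} and the exponential clustering theorem \cite{HK,NS06}. There are $v,\mu>0$ such that, for $A\in\cA_X$ and $B\in\cA_Z$ of norm one, with $X$ finite and disjoint from $Z$,
\begin{equation}\label{eq:LR}
\|[\tau_t(A),B]\|\le C|X|e^{v|t|-\mu d(X,Z)},\qquad
|\omega(AB)-\omega(A)\omega(B)|\le C|X|e^{-\mu d(X,Z)} .
\end{equation}
The first bound remains valid if interaction terms are deleted.

For finite $X$ we have $\cH=\cH_X\otimes\cH_{X^c}$, and $\Omega$ has finite Schmidt rank. Marginals on cofinite sets are therefore density matrices of finite rank, with $S(X^c)=S(X)$. We use the usual notation $S(P|X)$, $I(X:Z)$ and $I(X:Z|P)$, and the fidelity $\cF(\rho,\rho')=\|\sqrt\rho\sqrt{\rho'}\|_1$. The following facts are standard \cite{Wat}.

\begin{itemize}
\item[(E1)] If $P,X,X''$ are disjoint and $X'\subset X$, then $-S(P|X'')\le S(P|X)\le S(P|X')$ in every state. These are weak monotonicity and strong subadditivity.
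\item[(E2)] If two states on $P\cup X$ are at trace distance $\eps$, their values of $S(P|X)$ differ by at most $C|P|\sqrt\eps$, whatever the size of $X$ \cite{Win}.
\item[(E3)] $\cF(\rho,\rho')\ge1-\frac12\|\rho-\rho'\|_1$, and $\cF(\omega_{X\cup Z},\omega_X\otimes\omega_Z)\ge e^{-I(X:Z)/2}$. By Uhlmann's theorem, the fidelity of the marginals of two vectors is their largest overlap after a unitary is applied to the complementary factor.
\item[(E4)] If $N$ states have pairwise fidelities at most $1/(2N)$, the Holevo quantity of their uniform ensemble is at least $\frac12\log N-\log2$. Indeed, the measurement of \cite{BK} identifies the state with error probability at most $N^{-1}\sum_{k\ne k'}\cF(\rho_k,\rho_{k'})\le\frac12$, and Fano's inequality and Holevo's bound apply.
\end{itemize}

The next lemma says that two regions are either strongly correlated or, after they are trimmed, almost independent.

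\begin{lemma}\label{lem:dich}
There are $C,\mu_0>0$ with the following property. Let $X$ be finite, let $Z$ be cofinite, and put $n=|Z^c|$. Suppose that $X'=X^{+\ell}$ and $Z'=Z^{+\ell}$ are disjoint and that
\[
\cF(\omega_{X'\cup Z'},\omega_{X'}\otimes\omega_{Z'})\ge e^{-\mu_0\ell}.
\]
The latter holds in particular if $I(X':Z')\le2\mu_0\ell$. Then
\[
\|\omega_{X\cup Z}-\omega_X\otimes\omega_Z\|_1\le Cne^{-2\mu_0\ell},\qquad I(X:Z)\le Cn^2e^{-\mu_0\ell}.
\]
\end{lemma}

\begin{proof}
Let $O\in\cA_{X\cup Z}$ be local and self-adjoint, with $\|O\|\le1$. Delete the terms $h_z$ that cross the boundary of $X'$ or of $Z'$, and call the resulting dynamics $\tau^0$. At most $Cn$ terms are deleted, each at distance at least $\ell-2R$ from $X\cup Z$. Duhamel's formula and \eqref{eq:LR} give
$\|\tau_t(O)-\tau^0_t(O)\|\le Cne^{v|t|-\mu\ell}$. Put
\[
\tilde O=\int g(t)\,\tau_t^0(O)\,dt\in\cA_{X'\cup Z'},\qquad g(t)=(\pi\ell)^{-1/2}e^{-t^2/\ell}.
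\]
Splitting the integral at $|t|=\mu\ell/2v$ shows that $\tilde O$ is within $Cne^{-c\ell}$ of $\int g(t)\tau_t(O)dt$. The latter maps $\Omega$ to $e^{-\ell H^2/4}O\Omega$. By the gap, there is $\mu_0>0$ such that
\[
\|(\tilde O-a)\Omega\|\le\eta:=Cne^{-3\mu_0\ell},\qquad a=\omega(O).
\]

Now take two decoupled copies of the system. Let $\cA_{X'}$ act on the first and $\cA_{Z'}$ on the second. This embedding of $\cA_{X'\cup Z'}$ intertwines $\tau^0$ with $\tau^0\otimes\tau^0$, and the vector $\Omega\otimes\Omega$ induces the state $\rho'=\omega_{X'}\otimes\omega_{Z'}$. The doubled system has finite range and gap $\gamma$. The same estimate, with adjusted constants, therefore gives
$\|(\tilde O-b)\sqrt{\rho'}\|_2\le\eta$, where $b=(\omega_X\otimes\omega_Z)(O)$.

With $\rho=\omega_{X'\cup Z'}$ we have
\[
(a-b)\sqrt\rho\sqrt{\rho'}=\sqrt\rho\,(a-\tilde O)\sqrt{\rho'}+\sqrt\rho\,(\tilde O-b)\sqrt{\rho'} .
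\]
Taking trace norms yields $|a-b|\,\cF(\rho,\rho')\le2\eta$. This proves the first bound, and the second follows from (E2).
\end{proof}

\section{Mutual information across a pinched collar}\label{sec:collar}

\subsection{Notation and statement of the estimate}

A \emph{$\rho$-cell} is a square of the grid with mesh $\rho$. The scales $\rho$ and $L$ are always powers of two. For a cell $P$, let $\partial P$ be the union of the four cells that share an edge with it. For an $L$-cell $P$ put
\[
\kappa(L)=S(P)+S(P|\partial P)=I\big(P:(P\cup\partial P)^c\big).
\]
The collar $\partial P$ is pinched to zero width at the corners of $P$. The area law alone gives $\kappa(L)=O(L)$. We need much more.

\begin{thm}\label{thm:kappa}
$\kappa(L)/\log L\to0$ as $L\to\infty$.
\end{thm}

\subsection{Entropies to leading order}

We start with a very thick collar. The first part of the proof plays entropy against clustering, as in \cite{BH}.

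\begin{lemma}\label{lem:thick}
There is an integer $K$ such that every square $A$ of sufficiently large side $n$ satisfies
$S(A)+S(A|A^{+Kn}\setminus A)\le1$.
\end{lemma}

\begin{proof}
The quantity in question is $I(A:Z)$ with $Z=(A^{+Kn})^c$. Put $X'=A^{+n}$ and $Z'=Z^{+n}$. Let $\Pi$ be the spectral projection of $\omega_{X'}$ onto eigenvalues at least $e^{-600\alpha n}$. Its rank is at most $e^{600\alpha n}$. Since $S(X')\le6\alpha n$, Markov's inequality gives $\omega(\Pi)\ge0.99$.

Compression by $\Pi$ thus changes each of $\omega_{X'\cup Z'}$ and $\omega_{X'}\otimes\omega_{Z'}$ by at most $0.2$ in trace norm. Apply clustering to the matrix units on the range of $\Pi$. It shows that the two compressions differ by at most $Cn^2e^{1200\alpha n-\mu(K-2)n}$. Choose $K$ with $\mu(K-2)>1200\alpha$. For large $n$ the fidelity of the two states is then at least $1/2$, and Lemma~\ref{lem:dich} with $\ell=n$ gives $I(A:Z)\to0$.
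\end{proof}

\begin{lemma}\label{lem:strip}
There is a function $\eta$ with $\eta(b)\to0$ as $b\to\infty$ such that the following holds for large $n$. Let $A$ be a rectangle with sides at most $n$. Let $Z$ be a finite set separated from $A$ by a horizontal or vertical strip of width $b\le n$. Then
\[
I(A:Z)\le1+(2K+1)\,n\,\eta(b).
\]
\end{lemma}

\begin{proof}
The four orientations are treated alike. Enlarging $A$, we may assume that $A=[0,n)^2$ and $Z\subset\{x_2\ge n+b\}$.

Let $s(a,b)$ be the entropy of a rectangle of width $a$ and height $b$. By strong subadditivity and translation invariance, it is concave in each variable. Hence $e(b)=\lim_{a\to\infty}s(a,b)/a$ exists and is concave. Since $0\le e\le\alpha$, it increases to a finite limit $e(\infty)$. We take $\eta(b)=e(\infty)-e(b)$.

Put $M=Kn$ and $p=(2K+1)n$. For $0\le i<m$ let $A_i=A+ipe_1$, and let $\mathbb A=\bigcup_iA_i$. The squares $A_i^{+M}$ tile a rectangle $D$ of width $mp$ and height $n+2M$. Define
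\[
D'=D\cap\{x_2<n+b\},\qquad O=D\setminus D',\qquad B=D\cap\{n\le x_2<n+b\}.
\]
The sets $Z+ipe_1$ are disjoint from $D'$. The chain rule, (E1) and Lemma~\ref{lem:thick} give
\begin{align*}
S(\mathbb A|D'\setminus\mathbb A)&\ge-\sum_iS(A_i|Z+ipe_1)=m\big(I(A:Z)-S(A)\big),\\
S(\mathbb A|D\setminus\mathbb A)&\le\sum_iS(A_i|A_i^{+M}\setminus A_i)\le m\big(1-S(A)\big).
\end{align*}
Subtracting these and using the chain rule once more,
\[
m\big(I(A:Z)-1\big)\le I(\mathbb A:O|D'\setminus\mathbb A)\le I(D'\setminus B:O|B)=S(D')+S(B\cup O)-S(B)-S(D).
\]
The four sets on the right are rectangles of width $mp$. Divide by $m$ and let $m\to\infty$. The right side tends to
\[
p\big(e(M+n+b)+e(M)-e(b)-e(n+2M)\big)\le p\,\eta(b).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cell}
There is a function $\eps$ with $\eps(\rho)\to0$ as $\rho\to\infty$ such that the following holds. Let $P$ be a $\rho$-cell, and divide its four neighbors into two groups, possibly empty, with unions $N_1$ and $N_2$. Then
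\begin{equation}\label{eq:cell}
S(P|N_1)+S(P|N_2)\le\eps(\rho)\rho .
\end{equation}
Consequently, let $X$ and $Z$ be disjoint unions of $\rho$-cells, with $X$ finite and $Z$ cofinite, and suppose that $P\cup\partial P$ is disjoint from $Z$. Then
\begin{equation}\label{eq:grow}
I(X\cup P:Z)\le I(X:Z)+\eps(\rho)\rho .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:cell} fails, so that for some grouping the left side is at least $c\rho$ along a sequence of scales. Pass to a subsequence along which
\[
f(X)=\lim\rho^{-1}S(\rho X\cap\Z^2)
\]
exists for every finite union $X$ of half-open dyadic squares of $\mathbb R^2$. This is possible by the area law, subadditivity and a diagonal argument. The function $f$ satisfies (E1) and is invariant under dyadic translations. Let $I_f$ be the mutual information formed with $f$. By Lemma~\ref{lem:strip}, $I_f(A:Z)=0$ whenever a strip of positive width, parallel to an axis, separates the rectangle $A$ from $Z$.

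\emph{Rectangles.} Write $f(a,b)$ for the value on an $a\times b$ rectangle. It is nonnegative and concave in $a$, so it extends continuously to $a>0$ and has a limit $f(0^+,b)$. Place two $a\times b$ rectangles side by side, with a gap of width $u$. Their union has entropy $2f(a,b)$. The Araki--Lieb inequality bounds this by $f(2a+u,b)+f(u,b)$. Letting $u\to0$ gives
\[
2f(a,b)\le f(2a,b)+f(0^+,b).
\]
A concave function with this property for all dyadic $a$ is affine. The same argument applies to $b$, so $f(a,b)=c_0+c_1a+c_2b+c_3ab$. The bounds $0\le f(a,b)\le\alpha(a+b)$ force $c_0=c_3=0$.

Let $P$ now be the unit square. Its mutual information with the left or right neighbor is $c_2$, and with the upper or lower neighbor it is $c_1$. Therefore
\begin{equation}\label{eq:sumrule}
\sum_{E\text{ a neighbor of }P}I_f(P:E)=2f(P).
\end{equation}

\emph{The neighbors are independent.} Let $E$ be the right neighbor and let $Z$ be a union of other neighbors. Write $E=E_u\cup E'$, where $E_u$ is the strip of width $u$ next to $P$. Then $I_f(E':Z)=0$, and (E1) gives
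\[
I_f(E:Z)=I_f(E_u:Z|E')\le f(E_u|E')+f(E_u|P)=2c_1u .
\]
Hence $I_f(E:Z)=0$. The same holds for the other three neighbors.

Independence gives $I_f(P:E|Z)=I_f(P\cup Z:E)\ge I_f(P:E)$. By the chain rule, $I_f(P:N_i)$ is thus at least the sum of $I_f(P:E)$ over the neighbors in $N_i$. With \eqref{eq:sumrule} we obtain $f(P|N_1)+f(P|N_2)\le0$. This contradiction proves \eqref{eq:cell}.

For \eqref{eq:grow} we may assume $P\not\subset X$. Let $N_1$ consist of the neighbors that lie in $X$. By (E1),
\[
I(X\cup P:Z)-I(X:Z)=S(P|X)-S(P|X\cup Z)\le S(P|N_1)+S(P|N_2).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kappa}}

We approach the corners of $P$ one scale at a time. Each step at scale $\rho$ adds $o(\rho)$ to the mutual information, and Lemma~\ref{lem:dich} removes this increase before the next step.

Let $Z=(P\cup\partial P)^c$. For $\rho\le L/4$, let $P_\rho$ be $P$ with its four corner $\rho$-cells removed, so that $d(P_\rho,Z)>\rho$. Put
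\[
X_\rho=(P_\rho)^{+\rho/8},\qquad X'_\rho=(P_{\rho/2})^{+\rho/8},\qquad Z_\rho=Z^{+\rho/8}.
\]
These sets are unions of $(\rho/8)$-cells, and $d(X'_\rho,Z_\rho)>\rho/4$. The set $X'_\rho\setminus X_\rho$ has at most $400$ such cells, and $X'_{L/4}$ has at most $34^2$. So \eqref{eq:grow} shows that
\begin{equation}\label{eq:step}
I(X'_\rho:Z_\rho)\le1+C\eps(\rho/8)\rho
\end{equation}
holds for $\rho=L/4$, and also holds at any scale with $I(X_\rho:Z_\rho)\le1$.

Let $r$ be the smallest power of two with $r\ge C_1\log L$, where $C_1$ is a large constant. Suppose that \eqref{eq:step} holds at a scale $\rho\ge2r$. For large $L$ its right side is at most $2\mu_0\ell$, where $\ell=\rho/16$. Moreover $X_{\rho/2}^{+\ell}=X'_\rho$ and $Z_{\rho/2}^{+\ell}=Z_\rho$. Lemma~\ref{lem:dich} gives
\[
I(X_{\rho/2}:Z_{\rho/2})\le CL^4e^{-\mu_0r/8}\le1,
\]
by the choice of $C_1$. By induction, $I(P_r:Z)\le I(X_r:Z_r)\le1$.

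Finally, restore the four corner $r$-cells using \eqref{eq:grow}. Their neighbors lie in $P\cup\partial P$. We obtain $\kappa(L)\le1+4\eps(r)r$. Since $r\to\infty$ and $r\le2C_1\log L$, this is $o(\log L)$. \qed

\section{The spectral flow and flux strings}\label{sec:flux}

\subsection{Dressed charges and locality}

Let $w_\gamma$ be the filter of \cite[Lemma 2.3]{BMNS}. It is even, nonnegative and of integral one. Its Fourier transform vanishes outside $(-\gamma,\gamma)$, and it is $O(e^{-c|t|/\log^2|t|})$ at infinity. Put $\tilde w_\gamma(t)=\operatorname{sgn}(t)\int_{|t|}^\infty w_\gamma$ and
\[
\cG(A)=\int w_\gamma(t)\tau_t(A)\,dt,\qquad \cI(A)=\int\tilde w_\gamma(t)\tau_t(A)\,dt .
\]
The gap and an integration by parts give, for local $A$,
\begin{equation}\label{eq:filter}
\cG(A)\Omega=\omega(A)\Omega,\qquad \cG(A)-A=\delta(\cI(A))=\cI(\delta(A)).
\end{equation}

Call an observable \emph{almost local} at $z$ if it is within $Ce^{-cr^{2/3}}$ of $\cA_{\{z\}^{+r}}$ for all $r$. By \eqref{eq:LR}, $\cG$ and $\cI$ map observables supported near $z$ to almost local ones. Following Kitaev \cite[Appendix D]{Kit}, set $\tilde h_z=\cG(h_z)-\omega(h_z)$. Since $\tau_t$ commutes with $\delta$,
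\begin{equation}\label{eq:FF}
\tilde h_z\Omega=0,\qquad \delta(A)=i\sum_z[\tilde h_z,A]\quad\text{for almost local }A .
\end{equation}

For $D\subset\Z^2$ define
\[
k^D_z=\cI\big(i[h_z,Q_{D\cap\{z\}^{+R}}]\big),\qquad K_D=\sum_zk_z^D,\qquad \bar Q_D=Q_D+K_D,
\]
where the sums are formal if $D$ is infinite. The term $k_z^D$ vanishes unless $\{z\}^{+R}$ meets both $D$ and $D^c$. It is self-adjoint, almost local at $z$, and covariant under $\tr_1,\tr_2$. It is also \emph{neutral}, that is, invariant under $\rot_s$, and $k_z^{D^c}=-k_z^D$. The operator $-K_D$ is the generator at $s=0$ of the spectral flow of the family $e^{isQ_D}He^{-isQ_D}$ \cite[Corollary 2.8]{BMNS}. For finite $D$, \eqref{eq:filter} gives
\begin{equation}\label{eq:Qbar}
\bar Q_D\Omega=\cG(Q_D)\Omega=\nu|D|\,\Omega .
\end{equation}

Let $\Gamma_1=\{x_1<0\}$ and $\Gamma_2=\{x_2\ge0\}$. The Hall conductance, in units of $e^2/h$, is the absolutely convergent sum \cite{KS,BCFO}
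\begin{equation}\label{eq:sigma}
\sigma=2\pi i\,\omega\big([K_{\Gamma_2},K_{\Gamma_1}]\big).
\end{equation}
This formula fixes our choice of orientation.

From now on $L$ is a large power of two. We write $\approx$ for equality up to an error $O(L^{-\infty})$ in norm, uniformly in all parameters that occur. An operator is \emph{localized} in $X$ if it is $\approx$ an element of $\cA_X$. For a unit vector $\psi$, ``$\psi\approx\omega$ on $X$'' refers to the trace distance of the marginals on $X$. The following facts hold for every fixed $\eps>0$ and every $X$ of diameter $O(L)$.

\begin{itemize}
\item[(L1)] If $A$ is localized in $X$, then $\cG(A)$ and $\cI(A)$ are localized in $X^{+\eps L}$.
\item[(L2)] Let $G$ be a finite sum of terms $q_x$ and $\pm k_z^D$, boundedly many at each site, and let $|s|\le2\pi L^{1/4}$. If $A$ is localized in $X$, then $e^{isG}Ae^{-isG}$ is localized in $X^{+\eps L}$. Up to $\approx$, it depends only on the terms of $G$ centered in $X^{+\eps L}$.
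\end{itemize}

The first follows from \eqref{eq:LR}. The second follows from Duhamel's formula and the Lieb--Robinson bound for almost local interactions \cite[Theorem 4.6]{BMNS}, \cite{NSY}. That bound estimates commutators at distance $r$ by $e^{C|s|-\sqrt r}$ times a polynomial in $L$, which is negligible for $r\ge\eps L$.

\subsection{Flux strings}

For $a\in\{0,-1\}$ let $J_a$ be the segment from $(a,0)$ to $(10L,0)$, and put
\[
K_a=\sum_{z:\ a\le z_1<10L}k_z^{\Gamma_2}.
\]
Let $\rot_s^{\Gamma_2}$ be the gauge rotation restricted to $\Gamma_2$, and solve
\[
U_a'(s)=iU_a(s)\,\rot^{\Gamma_2}_s(K_a),\qquad U_a(0)=1 .
\]
Thus $U_a(s)^*$ is the spectral flow of the gauge rotation, with its generator restricted to $J_a$. Set $W_a=U_a(2\pi)$. By periodicity, $U_a(2\pi k)=W_a^k$ for $k\in\Z$. We write $W=W_0$ and $\psi_k=W^k\Omega$.

Let $E$ be a rectangle with sides $O(L)$ whose bottom row contains $J_a$, and whose other sides are at distance at least $\eps L$ from $J_a$. The unitary $e^{is(Q_E+K_a)}e^{-isQ_E}$ solves the same equation as $U_a(s)$, up to $\approx$. Since $e^{2\pi iQ_E}=1$,
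\begin{equation}\label{eq:W}
W_a^k\approx e^{2\pi ik(Q_E+K_a)},\qquad|k|\le L^{1/4}.
\end{equation}
In particular, (L2) applies to conjugation by $W_a^k$.

\begin{lemma}\label{lem:string}
Let $|k|\le L^{1/4}$.
\begin{enumerate}
\item $W_a^k$ is localized in $J_a^{+\eps L}$.
\item $W_a^k\Omega\approx\omega$ on $[L,9L]\times[-2L,2L]$, and on any set at distance at least $\eps L$ from $J_a$.
\item Let $D$ be the box $\{|x|\le5L\}$, shifted vertically by at most $L/10$. Then
$(\bar Q_D-\nu|D|)\psi_k\approx k\sigma\psi_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the equation for $U_a$, and it implies the second claim in (2). Take $E=[-7L,17L]\times[0,7L]$ and $G=Q_E+K_a$. The terms of $\bar Q_E-G$ are far from the box in (2). By (L2), conjugation by $e^{isG}$ agrees on that box with conjugation by $e^{is\bar Q_E}$. The latter preserves $\omega$ by \eqref{eq:Qbar}. This proves (2).

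Part (3) is Laughlin's argument; compare \cite{KS,BCFO}. Put
\[
\Theta=-i\big([Q_{\Gamma_2},K_{\Gamma_1}]+[K_{\Gamma_2},Q_{\Gamma_1}]+[K_{\Gamma_2},K_{\Gamma_1}]\big).
\]
By neutrality, only terms near the origin contribute, so $\Theta$ is almost local. Approximating half-planes by rectangles in \eqref{eq:Qbar} gives $\omega([\bar Q_{\Gamma_i},A])=0$ for almost local $A$. By the Jacobi identity, $\omega([\Theta,A])=0$ as well. Irreducibility then gives $\Theta\Omega=\omega(\Theta)\Omega$. Taking $A=k_z^{\Gamma_1}$ or $A=k_z^{\Gamma_2}$ and summing over $z$, we see that each of the first two commutators in $\Theta$ has expectation $-\omega([K_{\Gamma_2},K_{\Gamma_1}])$. Hence
\[
\Theta\Omega=\frac{\sigma}{2\pi}\Omega .
\]

Write $\bar Q_D=Q_D+K'+K''$. Here $K'$ consists of the terms on the right side of $D$ within distance $L$ of the horizontal axis. By (1), $[W^k,K'']\approx0$. By neutrality, $-i[G,Q_D+K']\approx\Theta'$, where $\Theta'$ is the translate of $\Theta$ to the point at which $J_0$ leaves $D$. Using \eqref{eq:W} and then (L2),
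\[
W^{-k}\bar Q_DW^k-\bar Q_D\approx\int_0^{2\pi k}e^{-isG}\Theta'e^{isG}\,ds\approx\int_0^{2\pi k}e^{-is\bar Q_E}\Theta'e^{is\bar Q_E}\,ds .
\]
The last operator maps $\Omega$ to $k\sigma\Omega$.
\end{proof}

\subsection{An invisible flux}

For $0<u<1$ define the ring
\[
\cR(u)=\{x:\ (5-u)L\le|x|\le(5+u)L\}.
\]
It surrounds the left end of the string but not the right end.

\begin{prop}\label{prop:invisible}
For every large $L$ there is an integer $j=j(L)$, with $1\le j\le L^{1/4}$, such that $\psi_j\approx\omega$ on $\cR(0.4)$.
\end{prop}

\begin{proof}
\emph{Step 1: the ring holds little information.} Let $N=\lfloor L^{1/4}\rfloor$. Let $S_k$ denote entropy in the state $\psi_k$, for $0\le k<N$, and let $\bar S$ denote entropy in the uniform mixture of these states. The Holevo quantity $\chi(X)=\bar S(X)-N^{-1}\sum_kS_k(X)$ increases with $X$.

Shift the grid of $L$-cells so that the cell $P_{m,n}$ is centered at $(mL,nL)$. Let $Y$ be the union of the cells with $\max(|m|,|n|)=5$, so that $Y\supset\cR(0.49)$. Put $Y_0=Y\setminus P_{5,0}$. By Lemma~\ref{lem:string}(2) and (E2), $\chi(Y_0)\approx0$.

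Let $P$ be one of $P_{4,0},P_{5,0},P_{6,0}$, and let $X$ be a finite set disjoint from $P$. Then
\[
\chi(X\cup P)-\chi(X)=\bar S(P|X)-N^{-1}\sum_kS_k(P|X).
\]
By (E1), the right side is at most
\[
\begin{cases}
\bar S(P)+N^{-1}\sum_kS_k(P|\partial P)&\text{if }\partial P\cap X=\emptyset,\\[2pt]
\bar S(P|\partial P)+N^{-1}\sum_kS_k(P)&\text{if }\partial P\subset X.
\end{cases}
\]
All the states are $\approx\omega$ on $P\cup\partial P$, so both expressions are $\approx\kappa(L)$. Starting from $Y_0$, add $P_{4,0}$ and then $P_{6,0}$, using the first case. Then add $P_{5,0}$, using the second. By Theorem~\ref{thm:kappa},
\[
\chi(Y)\le3\kappa(L)+o(1)=o(\log N).
\]
By (E4), there are $k>k'$ whose marginals on $Y$ have fidelity $F\ge1/(2N)$. By (E3), there is a unitary $U$ commuting with $\cA_Y$ such that $\langle\psi_k,U\psi_{k'}\rangle=F$.

\emph{Step 2: overlapping states agree.} Let $O\in\cA_{\cR(0.45)}$ be self-adjoint, with $\|O\|\le1$. Choose a self-adjoint $O_1\in\cA_{\cR(0.46)}$ with $O_1\approx W^{-k}OW^k$. Put $A=\cI(O_1)$ and $U_1=W^{-k}UW^k$. By \eqref{eq:filter} and \eqref{eq:FF},
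\begin{align*}
\big\langle\psi_k,(O-\langle\psi_k,O\psi_k\rangle)U\psi_{k'}\big\rangle
&\approx\big\langle\Omega,(O_1-\cG(O_1))U_1\psi_{k'-k}\big\rangle\\
&=-i\sum_z\big\langle\Omega,[\tilde h_z,A]U_1\psi_{k'-k}\big\rangle\\
&\approx i\sum_{z\in\cR(0.47)}\big\langle\Omega,A\tilde h_zU_1\psi_{k'-k}\big\rangle .
\end{align*}
For $z\in\cR(0.47)$, the operator $W^k\tilde h_zW^{-k}$ is localized in $Y$, so $[\tilde h_z,U_1]\approx0$. Lemma~\ref{lem:string}(2) gives $\|\tilde h_z\psi_{k'-k}\|^2\approx\omega(\tilde h_z^2)=0$. There are $O(L^2)$ terms, so the sum is $\approx0$. Thus
\[
\langle\psi_k,OU\psi_{k'}\rangle\approx F\,\langle\psi_k,O\psi_k\rangle .
\]
Exchange $k$ with $k'$ and $U$ with $U^*$, and take complex conjugates. Since $[O,U]=0$, the same number is $\approx F\langle\psi_{k'},O\psi_{k'}\rangle$. As $F\ge1/(2N)$, the states $\psi_k$ and $\psi_{k'}$ agree on $\cR(0.45)$ up to $\approx$.

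For $O\in\cA_{\cR(0.4)}$, apply this to $W^{k'}OW^{-k'}$, which is localized in $\cR(0.45)$. The claim follows with $j=k-k'$.
\end{proof}

\section{Partial translations and commensurability}\label{sec:main}

\subsection{Translating the inside of the ring}

\begin{lemma}\label{lem:V}
There is a unitary $V$, supported in $\{|x|\le5.1L\}$, such that $V\Omega\approx\Omega$ and $V^*AV=\tr_1(A)$ for all $A$ supported in $\{|x|<4.9L\}$.
\end{lemma}

\begin{proof}
Let $X=\{|x|<4.9L\}$, $Z=\{|x|>5.1L\}$ and $\ell=L/32$. Cover $X^{+(\ell+1)}$ and $Z^{+\ell}$ by the $(L/64)$-cells that meet them. The two covers are disjoint and not adjacent. The first has boundedly many cells, so by \eqref{eq:grow} their mutual information is $o(L)$. Lemma~\ref{lem:dich} shows that $\omega$ is $\approx$ a product state between $X^{+1}$ and $Z$.

Let $\Pi$ be a unitary supported in $\{|x|\le5L\}$ with $\Pi^*A\Pi=\tr_1(A)$ for $A\in\cA_X$. It is obtained from a cyclic shift of each row and on-site unitaries. By the product property and $\omega\circ\tr_1=\omega$, we have $\Pi\Omega\approx\omega$ on $X\cup Z$. Uhlmann's theorem gives a unitary $V_0\in\cA_{\cR(0.1)}$ with $V_0\Pi\Omega\approx\Omega$. Take $V=V_0\Pi$.
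\end{proof}

Fix $j$ as in Proposition~\ref{prop:invisible}. Write $\psi=W_0^j\Omega$ and $\psi'=W_{-1}^j\Omega$. Let $h$ be either $L/64$ or $L/64+1$, and put $V_h=\tr_2^h(V)$. A priori, $V$ is under control only on states that look like $\omega$ on the ring. This is why the invisible flux is needed.

\begin{lemma}\label{lem:move}
\begin{enumerate}
\item There is a phase $\lambda$ such that $\psi'\approx\lambda V\psi$.
\item $V^*V_h\,T^h\psi\approx e^{-2\pi ij\sigma\phi h}\,T^h\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first show that $V\psi$ and $\psi'$ agree, up to $\approx$, on every box of radius $L/100$. Such a box lies in one of three regions.

In $\{|x|<4.9L\}$, the state $V\psi$ is that of the string $\tr_1^{-1}(W_0)^j$. This string differs from $W_{-1}^j$ only near the right end, so (L2) applies. In $\{|x|>5.1L\}$, the unitary $V$ acts trivially, and $W_0^j$ differs from $W_{-1}^j$ only near the left end. If $A$ is supported in a box contained in $\cR(0.15)$, then $V^*AV\in\cA_{\cR(0.2)}$. Proposition~\ref{prop:invisible} then gives $\langle V\psi,AV\psi\rangle\approx\omega(V^*AV)\approx\omega(A)$. This is $\approx\langle\psi',A\psi'\rangle$ by Lemma~\ref{lem:string}(2).

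Put $\xi=W_{-1}^{-j}V\psi$. The operator $W_{-1}^j\tilde h_z^2W_{-1}^{-j}$ is localized in a box of the above size and has expectation zero in $\psi'$. Hence $\tilde h_z\xi\approx0$, uniformly in $z$. Also $\xi\approx A_0\Omega$ for some bounded $A_0$ supported in $\{|x|\le11L\}$. By \eqref{eq:FF},
\[
HA_0\Omega=\sum_z\tilde h_zA_0\Omega\approx0 ;
\]
for $|z|>20L$ we used $\tilde h_zA_0\Omega=[\tilde h_z,A_0]\Omega$ and almost locality. By the gap, $\xi$ is $\approx$ a unit multiple of $\Omega$.

(2) Let $s=2\pi\phi h$ and $D=\{|x|\le5L\}$. For $A$ supported in $\{|x|\le4.8L\}$,
\[
V_h^*AV_h=\tr_2^h\tr_1\tr_2^{-h}(A)=\rot_s\tr_1(A).
\]
It follows that $V^*V_he^{isQ_D}$ commutes with all observables inside and outside $\cR(0.25)$, so it belongs to $\cA_{\cR(0.25)}$. The unitary $e^{-isQ_D}e^{is\bar Q_D}$ is generated by on-site rotations of $K_D$, for a time $O(L)$, so it is localized in the same ring. Thus
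\[
B=V^*V_h\,e^{is(\bar Q_D-\nu|D|)}
\]
is localized in $\cR(0.25)$, and $B\Omega\approx\Omega$. By Proposition~\ref{prop:invisible}, $T^h\psi\approx\omega$ on this ring. Therefore $\|(B-1)T^h\psi\|^2\approx\|(B-1)\Omega\|^2\approx0$. Finally, Lemma~\ref{lem:string}(3), applied to $D-he_2$, gives $e^{is(\bar Q_D-\nu|D|)}T^h\psi\approx e^{isj\sigma}T^h\psi$.
\end{proof}

The density enters when a string is compared with its vertical translate. Let
\[
D_a=[a-L/4,\,10L+L/4)\times[0,h).
\]

\begin{lemma}\label{lem:loop}
There are unitaries $M_a$, localized within distance $L$ of the origin, and $M$, localized within distance $L$ of $(10L,0)$, such that $M_{-1}\approx\tr_1^{-1}(M_0)$ and
\[
\big\langle T^hW_a^j\Omega,\ M_aM\,W_a^j\Omega\big\rangle\approx e^{2\pi ij\nu|D_a|},\qquad a\in\{0,-1\}.
\]
\end{lemma}

\begin{proof}
Near its top side, $D_a$ coincides with the complement of $\Gamma_2+he_2$. Therefore
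\[
\bar Q_{D_a}=G+K^{\rm left}+K^{\rm right},\qquad G=Q_{D_a}+K_a-\tr_2^h(K_a),
\]
where $K^{\rm left}$ and $K^{\rm right}$ collect the terms with $z_1<a$ and with $z_1\ge10L$.

The unitary $e^{isG}e^{-isQ_{D_a}}$ is generated by the rotation of $K_a-\tr_2^h(K_a)$ by $e^{isQ_{D_a}}$. The two parts of this generator are a distance $h$ apart, so they commute up to $\approx$. On the first part the rotation is $\approx\rot_s^{\Gamma_2}$. On the second it is, by neutrality, $\approx\rot_{-s}^{\Gamma_2+he_2}$. Hence
\[
e^{2\pi ijG}\approx\tr_2^h(W_a)^{-j}\,W_a^j .
\]

The unitary $e^{is\bar Q_{D_a}}e^{-isG}$ is generated by $e^{isG}(K^{\rm left}+K^{\rm right})e^{-isG}$. By (L2), at $s=2\pi j$ it is $\approx$ a product of two unitaries, localized within $L/2$ of the two ends of the string. Let $M_a$ and $M$ be their images under $A\mapsto\tr_2^h(W_a)^jA\,\tr_2^h(W_a)^{-j}$. By (L2), each depends only on the terms near its own end. Changing $a$ from $0$ to $-1$ applies $\tr_1^{-1}$ to the terms near the left end and leaves those near the right end unchanged. This gives the stated dependence on $a$. We have shown that
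\[
e^{2\pi ij\bar Q_{D_a}}\approx\tr_2^h(W_a)^{-j}M_aM\,W_a^j .
\]
Take the expectation in $\Omega$ and use \eqref{eq:Qbar}.
\end{proof}

\subsection{The commensurability theorem}

\begin{thm}\label{thm:main}
Under Assumptions \ref{ass:model}, \ref{ass:gap} and \ref{ass:area}, the number $\nu-\sigma\phi$ is rational. In particular, if $\phi=0$, the density $\nu$ is rational.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:move}(1), $\psi'\approx\lambda V\psi$, and hence $T^h\psi'\approx\lambda V_hT^h\psi$. By Lemmas~\ref{lem:V} and \ref{lem:loop}, $V^*M_{-1}MV\approx M_0M$. Using also Lemma~\ref{lem:move}(2),
\begin{align*}
e^{2\pi ij\nu|D_{-1}|}&\approx\langle T^h\psi',M_{-1}M\psi'\rangle
\approx\langle V^*V_hT^h\psi,M_0M\psi\rangle\\
&\approx e^{2\pi ij\sigma\phi h}\langle T^h\psi,M_0M\psi\rangle
\approx e^{2\pi ij\sigma\phi h}\,e^{2\pi ij\nu|D_0|}.
\end{align*}
Put $\beta=\nu-\sigma\phi$. Since $|D_{-1}|-|D_0|=h$, we obtain $e^{2\pi ij\beta h}\approx1$. This holds for two consecutive values of $h$, so $e^{2\pi ij\beta}\approx1$.

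Thus for every large $L=2^n$ there is a fraction $p_n/j_n$ with
\[
1\le j_n\le2^{n/4},\qquad|\beta-p_n/j_n|\le2^{-2n}.
\]
Consecutive fractions differ by at most $2^{1-2n}$, which is less than $1/(j_nj_{n+1})$. They are therefore equal. The sequence is eventually constant, and its value is $\beta$.
\end{proof}

\subsection{Thermodynamic limits of finite gapped systems}\label{sec:limit}

We use the following result \cite[Theorem 1.1]{OAI}. Fix an on-site dimension, an interaction range, a bound on the interaction terms and a gap. There is a constant $C$ such that, if a Hamiltonian with these parameters on a finite induced subgraph of $\Z^2$ has a unique ground state, then the entropy of every set is at most $C$ times the number of edges leaving it.

Let $\Lambda_n$ be either the square $[-n,n]^2$, or the sphere formed from two copies of it by joining corresponding boundary sites. The sphere is included because quantum Hall liquids are expected to have gapless edges on a square and degenerate ground states on a torus.

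\begin{cor}\label{cor:finite}
Let the model satisfy Assumption~\ref{ass:model}. Let $H_n$ be Hamiltonians on $\Lambda_n$ with uniformly bounded on-site dimension, range and interaction strength. Suppose that their terms within distance $n/2$ of the center of the first square are the $h_z$; elsewhere they are arbitrary. Suppose that each $H_n$ has a unique ground state and a gap at least $\gamma>0$. If $\omega$ is a weak-$*$ limit point of these ground states, restricted to the first square, and is invariant under $\tr_1$ and $\tr_2$, then $\nu-\sigma\phi\in\mathbb Q$.
\end{cor}

\begin{proof}
The inequality in Assumption~\ref{ass:gap} holds in finite volume and passes to the limit. For squares, Assumption~\ref{ass:area} is the quoted theorem.

For spheres, merge corresponding sites of the two squares. This gives a system on one square to which the quoted theorem applies. Let $X$ be a fixed $a\times b$ rectangle in the first square and let $\hat X$ be its copy in the second. The finite-volume entropies satisfy
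\[
S_n(X)\le S_n(X\cup\hat X)+I_n(X:\hat X)\le C(a+b)+I_n(X:\hat X).
\]
The distance between $X$ and $\hat X$ in $\Lambda_n$ tends to infinity while their sizes stay fixed. By exponential clustering, $I_n(X:\hat X)\to0$. So Assumption~\ref{ass:area} holds, and Theorem~\ref{thm:main} applies.
\end{proof}

Invariance under a sublattice of finite index is enough. If $\omega$ is invariant under $\tr_1^m$ and $\tr_2^m$, we group the sites into $m\times m$ blocks. This multiplies the mean density and the flux by $m^2$ and leaves $\sigma$ unchanged. Hence neither crystalline order with a finite unit cell nor topological order can produce a gapped state with an area law at irrational filling. For magnets that conserve $S^z$, a plateau described by such a state has rational magnetization. For bosonic Hofstadter models with bounded occupation, every such state lies on a line in the $(\phi,\nu)$ plane with slope $\sigma$ and rational intercept.

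Some questions remain. The area law has not been derived here from Assumption~\ref{ass:gap} alone. Our control of the denominator depends on the rate at which $\eta(b)$ tends to zero in Lemma~\ref{lem:strip}, and we have no estimate for that rate. Finally, the proof of Theorem~\ref{thm:kappa} relies on the fact that cells of one checkerboard color meet only at isolated points. It does not extend to three dimensions.

\end{document}
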